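# Uniqueness of equilibrium in Kyle's continuous-time model, and existence for arbitrary information flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuous-time insider trading model of Kyle and Back has exactly one equilibrium pricing rule, up to null sets, and one equilibrium law of value, order flow and price. Prices may be measurable functionals of the whole order history. The insider may randomise and may use any strategy of finite variation, including block trades. The number of assets and the square-integrable value distribution are arbitrary. We then let the insider learn through an arbitrary filtration. For every positive quadratic trading cost, an equilibrium exists and is unique, and it solves a causal Schrödinger problem.

## 1. Introduction

### Previous results

Kyle [Ky] constructed a linear equilibrium for his continuous-time model with a Gaussian asset value. Back [Ba] extended the construction to general distributions. Back, Cocquemas, Ekren and Lioui [BCEL] treated several assets by optimal transport; see also [CENV].

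Uniqueness has been known only within special classes of pricing rules. Back [Ba] considered smooth functions of the cumulative order, and Cho [Ch] considered functions of a weighted cumulative order. A wider class of this kind is studied in [CD].

Qiao and Zhang [QZ, Theorem 4.1] obtained the first uniqueness theorem in continuous time without such structure. It requires a short horizon, finitely many asset values, and a cost that forces the trading rate to be bounded. It therefore covers neither the original model nor quadratic costs. They record uniqueness in the original model as unresolved, even for a Gaussian value [QZ, Remark 2.3(iii)]. Monteiro and Tourky [MT] recently settled the corresponding question for the one-period Gaussian model.

When the insider learns over time, known constructions of equilibria use Gaussian or diffusion signals [BP, CS, CCD]; see also [AC]. Existence in general models is described as a challenging problem in [QZ].

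### What is new

* **Theorem 1** settles uniqueness in the original continuous-time model. The usual assumptions, that prices are Markovian and that the order flow looks like noise, are derived from equilibrium.
* **Theorem 2** treats every information flow. With quadratic costs it gives existence and uniqueness, with no smallness condition. Without costs it gives uniqueness of the pricing rule and a necessary and sufficient condition for existence.

### Method

We start from an idea of Çetin [Çe]. For an insider who knows the value at time zero, he showed that a quadratic penalty is the relative entropy of an $h$-transform of Brownian motion. He built an equilibrium from $h$-transforms that average to Wiener measure. This is a Schrödinger problem, as developed further in [AC].

We show that the causal version of this problem, including its zero-cost case, determines *every* equilibrium. By making the order flow Brownian, the insider secures its value against any pricing rule. Against rational prices she cannot do better, because she could submit the innovation process of the order flow instead.

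Maximal covariance with Brownian motion also underlies De Meyer's work on repeated market games [DM]. Saturation of a universal profit bound is also the pattern of [MT], with a different bound and proof. Causal transport comes from [La, ABZ], and it is used heuristically for Kyle models in [ENV].

## 2. Model and results

Trading in $d$ assets takes place on $[0,1)$. Write $\mathbb W$ for Wiener measure and $\gamma=N(0,I_d)$. All filtrations of processes are given the usual augmentation, unless called raw.

**Information.** Fix a standard Borel probability space $(E,\mathcal E,\mu)$, a filtration $(\mathcal E_t)$ on it, and $v\in L^2(\mu;\mathbb R^d)$. The state is $\xi\sim\mu$ and the asset value is $V=v(\xi)$. At time $t$ the insider knows $\mathcal E_t$. The *static case* is $\xi=V$ and $\mathcal E_t=\mathcal E$ for all $t$.

**Strategies.** A strategy consists of a filtered probability space $(\Omega,(\mathcal G_t),\mathbb P)$ carrying:

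* a $\mathcal G_0$-measurable state $\xi\sim\mu$;
* a standard $(\mathcal G_t)$-Brownian motion $B$, the noise demand;
* an adapted càdlàg position $\theta$, with $\theta_{0-}=0$ and finite variation on compact subsets of $[0,1)$.

We require *causality*: for each $t<1$, $(B_s,\theta_s)_{s\le t}$ is conditionally independent of $\xi$ given $\xi^{-1}(\mathcal E_t)$. This allows the insider to use her signals, the past noise and private randomisation. It is no restriction in the static case.

The order flow is $Y=B+\theta$, and $(\mathcal F_t)$ is its filtration. Let $S$ be the càdlàg version of $\mathbb E[V\mid\mathcal F_t]$.

Causality is preserved if we add to $\theta$ a continuous finite-variation process adapted to the filtration of $(B,\theta)$. It is also preserved by finite mixtures of strategies, which we form on the disjoint union of their spaces.

A strategy is *regular* if $d\theta=\alpha\,dt$ with $\int_0^t|\alpha_s|^2ds<\infty$ a.s. for every $t<1$. It is *inconspicuous* if it is regular and $Y$ has law $\mathbb W$.

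**Costs.** Fix $c\ge0$. If $c=0$, put $C(\theta)=0$. If $c>0$, only regular strategies with
$$C(\theta):=\frac c2\,\mathbb E\int_0^1|\alpha_t|^2dt<\infty$$
are allowed.

**Prices.** A *pricing rule* is an $\mathbb R^d$-valued functional $P_t(y)$ of càdlàg paths, progressively measurable for the raw canonical filtration, with
$$\|P\|^2:=\mathbb E\int_0^1|P_t(B)|^2dt<\infty. \tag{1}$$
This is the standard integrability condition under pure noise demand [Ba, ENV]. Modulo $dt\otimes\mathbb W$-null sets, the rules form a Hilbert space $\mathcal H$.

A strategy is *admissible* for $P$ if the gains
$$G_t=\int_{[0,t]}(V-P_s(Y))\cdot d\theta_s,\qquad t<1,$$
exist as Lebesgue–Stieltjes integrals and are bounded below by one integrable random variable. This excludes doubling strategies, as in [ENV]. The payoff is
$$J(P,\theta)=\mathbb E[G_1]-C(\theta),\qquad G_1:=\liminf_{t\uparrow1}G_t .$$

**Equilibrium.** The rule $P$ is *rational* for $\theta$ if, almost surely, $P_t(Y)=S_t$ for $(dt+|d\theta_t|)$-a.e. $t$. A pair $(P,\theta)$ is an *equilibrium* if $P$ is rational for $\theta$ and $\theta$ maximises $J(P,\cdot)$ among admissible strategies. We ask only for ex ante optimality, which follows from optimality conditional on the insider's initial information.

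### The original model

Consider the static case. By Brenier's theorem [Br], there is a convex $\phi:\mathbb R^d\to\mathbb R$ whose gradient pushes $\gamma$ to $\mu$. The Gaussian Poincaré inequality gives $\phi\in L^2(\gamma)$. Normalise $\int\phi\,d\gamma=0$, let $\Psi$ be the convex conjugate of $\phi$, and put
$$u(t,y)=\int\phi(y+\sqrt{1-t}\,z)\,\gamma(dz),\qquad H=\nabla_yu .$$
For $\eta\sim\gamma$, let $\kappa(x,\cdot)$ be the law of $\eta$ given $\nabla\phi(\eta)=x$. With $p_t$ the heat kernel, put
$$\rho(t,y,x)=\int\frac{p_{1-t}(z-y)}{p_1(z)}\,\kappa(x,dz).$$

**Theorem 1.** *Consider the static case with $c=0$, and suppose that $\mu$ is not supported on an affine hyperplane. In every equilibrium $(P,\theta)$:*

1. *$P_t(y)=H(t,y_t)$ for $dt\otimes\mathbb W$-a.e. $(t,y)$;*
2. *$Y$ is a Brownian motion and $V=\nabla\phi(Y_1)$ a.s.*

*In particular, $S_t=H(t,Y_t)$ and the law of $(V,Y,S)$ is unique. If $\theta$ is adapted to the filtration of $(V,Y)$, then*
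$$d\theta_t=\nabla_y\log\rho(t,Y_t,V)\,dt. \tag{2}$$
*Conversely, strategies satisfying 2 exist, and each forms an equilibrium with the rule $H(t,y_t)$.*

For one asset, the hypothesis only says that $V$ is not constant. For $V\sim N(\bar v,\sigma^2)$, the theorem gives Kyle's price $\bar v+\sigma Y_t$. The converse is the classical construction [Ba, BCEL], included for completeness. Section 4.3 shows that the theorem also holds when the insider is restricted to pure strategies on a fixed probability space.

### Arbitrary information

For an inconspicuous strategy put $U(\theta)=\mathbb E[V\cdot Y_1]-C(\theta)$. Define
$$M_c=\sup\{U(\theta):\theta\text{ inconspicuous}\}\in\big[0,\sqrt d\,\|V\|_2\big].$$
Let $R=\mu\otimes\mathbb W$. Let $\Pi$ be the set of *causal couplings* of $\mu$ and $\mathbb W$. These are the couplings $\pi$ with
$$\int\big(f-\mathbb E_\mu[f\mid\mathcal E_t]\big)(e)\,g(y)\,\pi(de,dy)=0 \tag{3}$$
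for all $t<1$, all bounded measurable $f$, and all bounded measurable $g$ depending only on $y|_{[0,t]}$. Write $\operatorname{Ent}$ for relative entropy.

**Theorem 2.** *Let the information flow be arbitrary. Restrict the insider to regular strategies, which is automatic when $c>0$.*

**(a)** *For every $c\ge0$, $\min_P\sup_\theta J(P,\theta)=M_c$. The minimum is attained at exactly one $P^c\in\mathcal H$.*

**(b)** *If $c>0$, the functional*
$$F(\pi)=\int v(e)\cdot y_1\,d\pi-c\operatorname{Ent}(\pi\mid R)$$
*has a unique maximiser $\pi^c$ on $\Pi$, and $F(\pi^c)=M_c$. An equilibrium exists. In every equilibrium, $P=P^c$, the pair $(\xi,Y)$ has law $\pi^c$, and $\theta$ is the finite-variation part of $Y$ in the filtration of $(\xi,Y)$. Thus the pricing rule and the law of $(\xi,B,\theta)$ are unique.*

**(c)** *If $c=0$, an equilibrium exists if and only if the supremum defining $M_0$ is attained. Every equilibrium has rule $P^0$, profit $M_0$, and price process $P^0(W)$ for an $(\mathcal F_t)$-Brownian motion $W$.*

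## 3. Three lemmas

In this section the information flow and $c\ge0$ are arbitrary.

**Lemma 3.** *Let $\theta$ be regular, and suppose that $Y$ is a Brownian motion for some subfiltration of $(\mathcal G_t)$. Let $q$ be progressive for that subfiltration, with $\mathbb E\int_0^1|q|^2dt<\infty$. Then $\int_0^tq\cdot d\theta$ has a square-integrable supremum in absolute value. As $t\uparrow1$, it converges to a variable of mean zero.*

*Consequently, an inconspicuous strategy is admissible for every rule $P$, and $J(P,\theta)=U(\theta)$.*

*Proof.* We have
$$\int_0^tq\cdot d\theta=\int_0^tq\cdot dY-\int_0^tq\cdot dB,$$
where the first Itô integral is taken in the subfiltration and the second in $(\mathcal G_t)$. This is clear for elementary $q$. It extends by approximation in $L^2(dt\otimes\mathbb P)$, using pathwise Cauchy–Schwarz on the left. Each Itô integral is a centred $L^2$-bounded martingale in its own filtration, which proves the first assertion.

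For the second, take $q=P(Y)$ and use (1) and $\mathbb E[V\cdot B_1]=0$. ∎

### The innovation strategy

For any strategy, the jumps of $Y$ are absolutely summable on compact intervals. Subtracting them leaves a continuous $(\mathcal G_t)$-semimartingale adapted to $(\mathcal F_t)$. By Stricker's theorem [Pr, Chapter II], it is an $(\mathcal F_t)$-semimartingale. Its quadratic variation is $tI_d$, so Lévy's theorem gives
$$Y=W+A. \tag{4}$$
Here $W$ is an $(\mathcal F_t)$-Brownian motion, and $A$ is $(\mathcal F_t)$-adapted, càdlàg and of locally finite variation, with $A_{0-}=0$.

We use two standard facts [LS, Chapter 7].

* If $\theta$ is regular, the law of $Y|_{[0,t]}$ is absolutely continuous with respect to Wiener measure for each $t<1$. Moreover, $dA=a\,dt$ with $\int_0^t|a|^2ds<\infty$ a.s.
* If $\mathbb E\int_0^1|\alpha|^2dt<\infty$, then $a_t=\mathbb E[\alpha_t\mid\mathcal F_t]$ for a.e. $t$.

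For regular $\theta$, define the *innovation strategy*
$$\theta^\circ=\theta-A=W-B .$$
Its order flow is $W$, so it is inconspicuous. If $c>0$, orthogonality gives
$$C(\theta)=C(\theta^\circ)+\frac c2\,\mathbb E\int_0^1|a_t|^2dt. \tag{5}$$

**Lemma 4.** *Let $\theta$ be any strategy admissible for $P$, and let $P$ be rational for $\theta$. Put*
$$K_t=\int_{[0,t]}(V-S_s)\cdot dA_s,\qquad K_1=\liminf_{t\uparrow1}K_t,\qquad m_t=\int_0^tA_{s-}\cdot dS_s .$$
*Then, for $t<1$,*
$$G_t=K_t+V\cdot W_t-\int_0^tS_{s-}\cdot dW_s-\int_0^t(V-S_{s-})\cdot dB_s, \tag{6}$$
$$\mathbb E[K_1\mid\mathcal F_t]\le m_t. \tag{7}$$
*In particular,*
$$\mathbb E[G_1]=\mathbb E[K_1]+\mathbb E[V\cdot W_1]\le\mathbb E[V\cdot W_1]. \tag{8}$$

*Proof.* By rationality we may replace $P(Y)$ by $S$ in the gains. Write $\theta=A+(W-B)$. The process $W-B$ is continuous and of finite variation. Left Riemann sums therefore give
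$$\int S\cdot d(W-B)=\int S_-\cdot dW-\int S_-\cdot dB,$$
and (6) follows. The process $G-K$ has an integrable supremum in absolute value, and it converges to a variable of mean $\mathbb E[V\cdot W_1]$. Hence $K$ is bounded below by an integrable variable.

Integration by parts gives
$$K_t=(V-S_t)\cdot A_t+m_t .$$
Let $\tau_n=\inf\{t:|A_t|>n\}\wedge(1-1/n)$. Then $\tau_n\uparrow1$, and $m^{\tau_n}$ is a square-integrable $(\mathcal F_t)$-martingale. Conditioning on each event $\{|A_{\tau_n}|\le k\}$ separately gives
$$\mathbb E[K_{\tau_n}\mid\mathcal F_{\tau_n}]=m_{\tau_n}.$$
Thus $\mathbb E[K_{\tau_n}\mid\mathcal F_t]=m_t$ on $\{\tau_n>t\}$. The conditional Fatou lemma yields (7). Taking $t=0$ yields (8). ∎

If $\theta$ in Lemma 4 is regular, (5) and (8) give
$$J(P,\theta)\le U(\theta^\circ)-\frac c2\,\mathbb E\int_0^1|a_t|^2dt\le M_c, \tag{9}$$
where the integral term is omitted when $c=0$.

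### Identifying the pricing rule

Call $P$ a *minimax rule* if $J(P,\theta)\le M_c$ for every regular admissible $\theta$. The next lemma is a first-order condition that needs no continuity of $P$.

**Lemma 5.** *There is at most one minimax rule in $\mathcal H$. If $P$ is minimax and $\theta$ is regular with $U(\theta^\circ)=M_c$, then*
$$P_t(W)=S_t\qquad dt\otimes\mathbb P\text{-a.e.}$$

*Proof.* Let $P$ be minimax, let $\theta$ be any regular strategy, and put $\delta=M_c-U(\theta^\circ)$. Fix $0\le s<r<1$ and an $\mathcal F_s$-measurable vector $g$ with $|g|\le1$. We claim that, for $0<\varepsilon\le1/4$,
$$\Big|\mathbb E\int_s^rg\cdot(V-P_t(W))\,dt\Big|\le\frac\delta\varepsilon+\Lambda\sqrt\varepsilon, \tag{10}$$
where $\Lambda$ depends only on $d$, $c$, $\|V\|_2$ and $\|P\|$.

Define
$$\tau=r\wedge\inf\{t\ge s:|W_t-W_s+\varepsilon g(t-s)|\ge\varepsilon^{-1/2}\},$$
$$\theta^\varepsilon_t=\theta^\circ_t+\varepsilon g\,(t\wedge\tau-s)^+ .$$
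The order flow $W^\varepsilon=B+\theta^\varepsilon$ is $(\mathcal F_t)$-adapted. The Girsanov density
$$D=\exp\big(-\varepsilon g\cdot(W_\tau-W_s)-\tfrac12\varepsilon^2|g|^2(\tau-s)\big)$$
satisfies $|\log D|\le3\sqrt\varepsilon$. Under $D\cdot\mathbb P$, the process $W^\varepsilon$ is an $(\mathcal F_t)$-Brownian motion. This measure agrees with $\mathbb P$ on $\mathcal F_s$. So $(g,W^\varepsilon)$ has the same law under $D\cdot\mathbb P$ as $(g,W)$ has under $\mathbb P$. It follows that
$$\mathbb E\int_0^1|P_t(W^\varepsilon)|^2dt\le e^3\|P\|^2, \tag{11}$$
$$\Big|\mathbb E\int_s^rg\cdot\big(P_t(W^\varepsilon)-P_t(W)\big)dt\Big|\le\|D-1\|_\infty\,e^{3/2}\|P\|=O(\sqrt\varepsilon). \tag{12}$$

Apply Lemma 3 to $\theta^\circ$ and $(\mathcal F_t)$, first with $q=P(W^\varepsilon)$ and then with $q=g\mathbf 1_{(s,\tau]}$. The first application shows that $\theta^\varepsilon$ is admissible and that $\int P(W^\varepsilon)\cdot d\theta^\circ$ has mean zero. The second removes the cross term in the cost. Therefore
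$$M_c\ge J(P,\theta^\varepsilon)\ge U(\theta^\circ)+\varepsilon\,\mathbb E\int_s^\tau g\cdot(V-P_t(W^\varepsilon))\,dt-\frac{c\varepsilon^2}2 .$$
Doob's inequality gives $\mathbb P(\tau<r)\le4d\varepsilon$. By (11) and Cauchy–Schwarz, replacing $\tau$ by $r$ changes the expectation by $O(\sqrt\varepsilon)$. Now use (12), and repeat with $-g$. This proves (10).

If $\delta=0$, let $\varepsilon\downarrow0$. Then $S-P(W)$ is orthogonal to every process $g\mathbf 1_{(s,r]}$. These processes span a dense subspace of the square-integrable progressive processes, so $S=P(W)$ a.e.

Finally, let $P$ and $P'$ both be minimax. Apply (10) to both, using inconspicuous strategies with $\delta\to0$. For these strategies $W=Y$, and we take $g$ to be a fixed function of $Y|_{[0,s]}$. Subtracting the two expectations eliminates $V$. Letting $\delta\to0$ and then $\varepsilon\to0$ gives
$$\mathbb E\int_s^rg(B)\cdot(P_t-P'_t)(B)\,dt=0 .$$
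Hence $P=P'$ in $\mathcal H$. ∎

## 4. Proof of Theorem 1

### 4.1 Preliminaries and the converse

Since $\phi$ and $\nabla\phi$ belong to $L^2(\gamma)$, the function $u$ is smooth on $[0,1)\times\mathbb R^d$ and solves $u_t+\frac12\Delta u=0$. It is convex in $y$, and $u(t,\cdot)\ge\phi$ by Jensen's inequality. For a Brownian motion $X$, the processes
$$H(t,X_t)\qquad\text{and}\qquad u(t,X_t)=\int_0^tH(s,X_s)\cdot dX_s$$
are $L^2$-bounded martingales, with limits $\nabla\phi(X_1)$ and $\phi(X_1)$.

The Hessian $\nabla^2u$ is everywhere positive definite. To see this, suppose $e^\top\nabla^2u(t,y)e=0$ for some $e\neq0$. For $s\in(t,1)$, this number is a Gaussian average of the continuous nonnegative function $e^\top\nabla^2u(s,\cdot)e$. So $\nabla^2u(s,\cdot)e\equiv0$, and $e\cdot H(s,\cdot)$ is constant. Letting $s\uparrow1$ shows that $e\cdot V$ is constant, contrary to the hypothesis.

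For $\eta\sim\gamma$ we have $\Psi(\nabla\phi(\eta))=\eta\cdot\nabla\phi(\eta)-\phi(\eta)$, so $\Psi\in L^1(\mu)$. For any coupling of $V\sim\mu$ and $\eta\sim\gamma$, Fenchel's inequality gives
$$\mathbb E[V\cdot\eta]\le\mathbb E\Psi(V),\quad\text{with equality iff }V=\nabla\phi(\eta)\text{ a.s.} \tag{13}$$

Take $\eta\sim\gamma$ independent of $B$, put $V=\nabla\phi(\eta)$, and define the bridge strategy
$$d\theta^*_t=\frac{\eta-Y^*_t}{1-t}\,dt,\qquad Y^*=B+\theta^*.$$
Given $\eta$, the process $Y^*$ is a Brownian bridge ending at $\eta$. So $\theta^*$ is inconspicuous and satisfies conclusion 2. By (13), $M_0=\mathbb E\Psi(V)$.

Now let any admissible strategy face the rule $H$. Convexity gives $u(s,Y_s)-u(s,Y_{s-})\le H(s,Y_s)\cdot\Delta\theta_s$. By Itô's formula,
$$G_t\le V\cdot Y_t-u(t,Y_t)-\int_0^t(V-H(s,Y_s))\cdot dB_s, \tag{14}$$
with equality if $\theta$ is continuous. Also $V\cdot Y_t-u(t,Y_t)\le\Psi(V)$. Thus the local martingale $-\int(V-H)\cdot dB$ is bounded below by an integrable variable, and Fatou's lemma gives $J(H,\theta)\le M_0$.

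Suppose that $\theta$ satisfies conclusion 2. Then (14) is an equality, and it shows that $\theta$ is admissible with payoff $M_0$. Moreover, $S_t=H(t,Y_t)$. This proves the converse.

### 4.2 Uniqueness

Let $(P,\theta)$ be an equilibrium, with decomposition (4). We do not assume that $\theta$ is regular.

**Step 1: the price as a function of the innovation.** Optimality, Lemma 3, (8) and (13) give
$$M_0=J(P,\theta^*)\le J(P,\theta)=\mathbb E[K_1]+\mathbb E[V\cdot W_1]\le\mathbb E[V\cdot W_1]\le M_0 .$$
So equality holds throughout, and
$$J(P,\theta)=M_0,\qquad \mathbb E[K_1]=0,\qquad V=\nabla\phi(W_1).$$
Since $W$ is an $(\mathcal F_t)$-Brownian motion, $S_t=H(t,W_t)$. Letting $t\uparrow1$ in (6) now gives
$$G_1=K_1+\Psi(V)-\int_0^1(V-S_t)\cdot dB_t. \tag{15}$$

**Step 2: the pricing rule.** By Step 1, $P$ is a minimax rule. Apply Lemma 5 to $\theta^*$, which is its own innovation strategy. We get $P_t(Y^*)=H(t,Y^*_t)$ a.e., which is conclusion 1. By equality in (14), the expected gain of $\theta^*$ against $P$, conditional on $V$, is $\Psi(V)$.

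**Step 3: $K_1\ge0$ almost surely.** We construct a deviation that makes the event $\{K_1<0\}$ less likely. Put
$$Z=1-\tfrac12\mathbf 1_{\{K_1<0\}},\qquad Z_t=\mathbb E[Z\mid\mathcal G_t],\qquad z(V)=\mathbb E[Z\mid V].$$
The Kunita–Watanabe decomposition gives $d\langle Z,B\rangle_t=\zeta_t\,dt$ with $\mathbb E\int_0^1|\zeta|^2dt<\infty$. Let $b=\zeta/Z_-$, so that $|b|\le2|\zeta|$. Define
$$B'=B-\int_0^\cdot b_t\,dt,\qquad\theta'=\theta+\int_0^\cdot b_t\,dt .$$
By Girsanov's theorem, $B'$ is a $(\mathcal G_t)$-Brownian motion under the normalisation of $Z\cdot\mathbb P$. Since $B'+\theta'=Y$, the price is unchanged path by path.

The gains of $\theta'$ differ from $G$ by at most the integrable variable $\int_0^1|V-S_t||b_t|\,dt$. By (15),
$$G'_1=K_1+\Psi(V)-\int_0^1(V-S_t)\cdot dB'_t .$$

Let $(\Omega^*,\mathbb P^*)$ carry $\theta^*$. On $\Omega\sqcup\Omega^*$, use $(B',\theta')$ with measure $Z\cdot\mathbb P$ on the first part. Use the bridge strategy with measure $(1-z(V))\cdot\mathbb P^*$ on the second part. The total mass is one, $V$ has law $\mu$, and the noise is a Brownian motion. This is therefore an admissible strategy. Its payoff is
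$$\mathbb E[Z(K_1+\Psi(V))]+\mathbb E[(1-z(V))\Psi(V)]=M_0+\mathbb E[ZK_1]=M_0+\tfrac12\mathbb E[K_1^-].$$
Optimality forces $K_1\ge0$.

**Step 4: $A=0$.** By (7) and Step 3, the local martingale $m$ is nonnegative. It starts at zero, so it vanishes identically. Since $dS_t=\nabla^2u(t,W_t)\,dW_t$,
$$0=\langle m\rangle_t=\int_0^t|\nabla^2u(s,W_s)A_{s-}|^2ds .$$
The Hessian is invertible and $A$ is càdlàg, so $A=0$. Thus $Y=W$, and conclusion 2 follows from Step 1.

**Step 5: feedback strategies.** Given $V=x$, the process $Y$ is Brownian motion conditioned to have terminal law $\kappa(x,\cdot)$. Its density on $[0,t]$ with respect to Wiener measure is $\rho(t,Y_t,x)$. Its drift in the filtration of $(V,Y)$ is therefore $\nabla_y\log\rho$. If $\theta$ is adapted to that filtration, then $B=Y-\theta$ is a Brownian motion in it. Uniqueness of the semimartingale decomposition gives (2). ∎

### 4.3 Pure strategies on a fixed space

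Suppose that $(\mathcal G_t)$ is the filtration of $(V,B)$ on a fixed space, and that only strategies adapted to it are allowed. There are now fewer deviations, so we check that the proof survives.

Take $\theta^*$ to be the solution of (2). For $\mu$-a.e. $x$, the measure $\kappa(x,\cdot)$ has all exponential moments, so the drift is smooth on $[0,1)\times\mathbb R^d$. The weak solution described in Step 5 is therefore strong. Steps 1 and 2 then use only pure deviations. Only Step 3 needs a change.

Let $g$ be bounded and $\mathcal G_s$-measurable. Let $\tau\ge s$ be a stopping time, bounded away from $1$, such that $B-B_s$ is uniformly bounded on $[s,\tau]$. For real $\varepsilon$, use the bounded density
$$Z^\varepsilon=\exp\big(\varepsilon g\cdot(B_\tau-B_s)-\tfrac12\varepsilon^2|g|^2(\tau-s)\big).$$
It preserves the law of $V$, and $B'_t=B_t-\varepsilon g(t\wedge\tau-s)^+$. We recover $B$ nonanticipatively from $(V,B')$ by adding the drift $\varepsilon g$ from time $s$ until $\tau$ occurs. So $\theta'$ is a nonanticipative functional of $(V,B')$. Applying this functional to $(V,B)$ gives a pure strategy with payoff $M_0+\mathbb E[Z^\varepsilon K_1]$.

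This payoff is maximal at $\varepsilon=0$. Differentiating gives
$$\mathbb E[K_1\,g\cdot(B_\tau-B_s)]=0 .$$
By martingale representation, $K_1=\mathbb E[K_1\mid V]+\int_0^1\chi\cdot dB$ for some integrand $\chi$. Localising so that $\int_0^\tau|\chi|^2\mathbf 1_{\{t>s\}}dt$ is also bounded, we get $\mathbb E\int_s^\tau g\cdot\chi_t\,dt=0$. Hence $\chi=0$, and $K_1$ is a function of $V$.

Switching to $\theta^*$ on $\{K_1<0\}$ is now a pure deviation, and it increases the payoff by $\mathbb E[K_1^-]$. So $K_1\ge0$, and Steps 4 and 5 apply unchanged.

## 5. Proof of Theorem 2

All strategies in this section are regular.

### 5.1 Part (a)

By Lemma 3, $\sup_\theta J(P,\theta)\ge M_c$ for every $P$. By Lemma 5, it remains only to construct a minimax rule.

Let $\mathcal S$ be the class of strategies whose order flow has a bounded density $\ell$ with respect to $\mathbb W$. For $P\in\mathcal H$, let $\Phi_t(y)=\int_0^tP_s(y)\cdot dy_s$ be the Itô integral under $\mathbb W$. For $\theta\in\mathcal S$, the approximation used in Lemma 3 gives
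$$G_t=V\cdot(Y_t-B_t)-\Phi_t(Y)+\int_0^tP_s(Y)\cdot dB_s .$$
So $\theta$ is admissible for every rule, and
$$J(P,\theta)=\mathbb E[V\cdot Y_1]-\int\ell\,\Phi_1\,d\mathbb W-C(\theta).$$
By Itô's isometry, this is an affine and weakly continuous function of $P\in\mathcal H$.

Let $\mathcal S'\subset\mathcal S$ consist of the strategies with $\ell\ge1/2$. Let
$$\mathcal B=\{P\in\mathcal H:\|P\|^2\le2\,\mathbb E|V|^2\},$$
a weakly compact convex set. For $\theta\in\mathcal S'$, the predictable process $S_-$ can be written as $P^\theta(Y)$ for a progressive functional $P^\theta$. Since $\ell\ge1/2$,
$$\|P^\theta\|^2\le2\,\mathbb E\int_0^1|S_t|^2dt\le2\,\mathbb E|V|^2 .$$
Thus $P^\theta\in\mathcal B$. It is rational for $\theta$, so (9) gives $J(P^\theta,\theta)\le M_c$.

We claim that the weakly closed sets
$$\{P\in\mathcal B:J(P,\theta)\le M_c\},\qquad\theta\in\mathcal S',$$
have the finite intersection property. Suppose that this fails for $\theta^1,\dots,\theta^n$. Then the compact convex set
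$$\{(J(P,\theta^i)-M_c)_{i\le n}:P\in\mathcal B\}$$
is disjoint from $(-\infty,0]^n$. Separation gives a probability vector $w$ with $\sum_iw_iJ(P,\theta^i)>M_c$ for all $P\in\mathcal B$. The mixture $\bar\theta$ with weights $w$ belongs to $\mathcal S'$, and its payoff is this sum. Taking $P=P^{\bar\theta}$ gives a contradiction.

By compactness, some $P\in\mathcal B$ satisfies $J(P,\cdot)\le M_c$ on $\mathcal S'$. We extend this bound in two steps.

First, let $\theta\in\mathcal S$ and let $\theta'$ be inconspicuous. Their equal mixture lies in $\mathcal S'$, so
$$\tfrac12J(P,\theta)+\tfrac12U(\theta')\le M_c .$$
Taking the supremum over $\theta'$ gives $J(P,\theta)\le M_c$.

Second, let $\theta$ be any regular admissible strategy. The laws of $Y|_{[0,t]}$, $t<1$, have a continuous density process $\ell_t$ with respect to $\mathbb W$. Choose a raw stopping-time version of
$$\sigma_n=\inf\{t:\ell_t\ge n\}\wedge(1-1/n),$$
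and put $\tau_n=\sigma_n(Y)$. Local absolute continuity gives $\tau_n\uparrow1$ a.s.

The order flow of the stopped strategy $\theta^{\tau_n}$ follows $Y$ until $\tau_n$ and has independent Brownian increments afterwards. Its density is therefore $\ell_{\sigma_n}\le n$, so $\theta^{\tau_n}\in\mathcal S$. Its final gain is $G_{\tau_n}$, and its cost is at most $C(\theta)$. Fatou's lemma gives
$$J(P,\theta)\le\liminf_nJ(P,\theta^{\tau_n})\le M_c .$$
So $P^c:=P$ is a minimax rule. ∎

### 5.2 Characterisation of equilibria, and part (c)

Suppose that $\theta$ is inconspicuous and $U(\theta)=M_c$. It is optimal against $P^c$ by Lemma 3 and part (a). The rule $P^c$ is rational for it by Lemma 5. So $(P^c,\theta)$ is an equilibrium.

Conversely, let $(P,\theta)$ be an equilibrium. Lemma 3 gives $J(P,\theta)\ge M_c$, so equality holds throughout (9). Hence $P$ is minimax, and so $P=P^c$. Also $U(\theta^\circ)=M_c$, and Lemma 5 gives $S=P^c(W)$ a.e. This proves (c).

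If $c>0$, equality in (9) also forces $a=0$. The equilibria are then exactly the pairs $(P^c,\theta)$ with $\theta$ inconspicuous and $U(\theta)=M_c$.

### 5.3 Part (b)

We identify cost with entropy, as in [Çe]. We use Föllmer's theorem [Fö], applied conditionally on $\xi$, in the following form.

* Suppose $\mathbb E\int_0^1|\alpha|^2dt<\infty$, and let $\pi$ be the law of $(\xi,Y)$. Then
$$\operatorname{Ent}(\pi\mid R)=\tfrac12\,\mathbb E\int_0^1\big|\mathbb E[\alpha_t\mid\xi,Y_s,s\le t]\big|^2dt. \tag{16}$$
* Suppose that $\pi$ has first marginal $\mu$ and finite entropy. Let $L$ be its density process with respect to $R$ in the filtration of the coordinates $(e,y)$. Under $\pi$, the process $\theta^\pi=\int L^{-1}d\langle L,y\rangle$ is absolutely continuous, and $y-\theta^\pi$ is a Brownian motion in that filtration. Moreover, $\frac12\mathbb E_\pi\int_0^1|\dot\theta^\pi_t|^2dt=\operatorname{Ent}(\pi\mid R)$.

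**The two optimisation problems agree.** If $\theta$ is inconspicuous, the law $\pi$ of $(\xi,Y)$ lies in $\Pi$. By (16), $U(\theta)\le F(\pi)$. Equality requires $\theta$ to be adapted to the filtration of $(\xi,Y)$.

Conversely, let $\pi\in\Pi$ have finite entropy. We must check that $\theta^\pi$ is causal. Let $\mathcal D_t=\sigma(y_s:s\le t)$ and
$$L'_t=\mathbb E_R[L_1\mid\mathcal E_t\otimes\mathcal D_t].$$
Take $f,g$ as in (3) and write $f_t=\mathbb E_\mu[f\mid\mathcal E_t]$. By (3) and independence under $R$,
$$\mathbb E_R[L_tfg]=\mathbb E_\pi[f_tg]=\mathbb E_R[L'_tf_tg]=\mathbb E_R[L'_tfg].$$
So $L_t=L'_t$ a.s. It follows that $(y,\theta^\pi)|_{[0,t]}$ is $\mathcal E_t\otimes\mathcal D_t$-measurable up to null sets. Together with (3), this gives causality.

Thus $\theta^\pi$ is an inconspicuous strategy with $U(\theta^\pi)=F(\pi)$. Hence $M_c=\sup_\Pi F$.

**The maximiser exists and is unique.** The linear term of $F$ is bounded on $\Pi$, so a maximising sequence has bounded entropy. Its densities are then uniformly integrable, and a subsequence converges weakly in $L^1(R)$.

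The marginal constraints and (3) pass to the limit, and entropy is weakly lower semicontinuous. The linear term converges by truncation, because the marginals are fixed and $2|v\cdot y_1|\le|v|^2+|y_1|^2$. The limit $\pi^c$ is therefore a maximiser. It is unique because $\Pi$ is convex and entropy is strictly convex.

**Conclusion.** By Section 5.2, $(P^c,\theta^{\pi^c})$ is an equilibrium. Any equilibrium strategy is inconspicuous and satisfies
$$M_c=U(\theta)\le F(\pi)\le M_c .$$
So $\pi=\pi^c$, and $\theta$ is adapted to the filtration of $(\xi,Y)$. Then $B=Y-\theta$ is a Brownian motion in that filtration. Uniqueness of the semimartingale decomposition gives $\theta=\theta^{\pi^c}(\xi,Y)$. ∎

## 6. Positive costs are needed for general existence

The criterion in Theorem 2(c) can fail. The following example is related to the unbounded trading found in [CS].

Let $d=1$ and $c=0$. Let the insider observe a Brownian motion $X$ in real time, and let $V=X_1$. Clearly $M_0\le1$.

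Fix $h=1/n$, and do not trade on $[0,h]$. On $[kh,(k+1)h]$, for $1\le k<n$, let the increment of $Y$ follow the initial part of a Brownian bridge of duration $h(1+h)$ with endpoint
$$\sqrt{1+h}\,\big(X_{kh}-X_{(k-1)h}\big).$$
The blocks are independent Brownian motions, so this strategy is inconspicuous. It earns $(1-h)/\sqrt{1+h}$. Letting $n\to\infty$ shows that $M_0=1$.

An inconspicuous strategy attaining this value would have $Y_1=X_1$. By causality,
$$Y_t=\mathbb E[X_1\mid Y_s,s\le t]=\mathbb E[X_t\mid Y_s,s\le t].$$
Both $Y_t$ and $X_t$ have variance $t$, so $Y=X$. Then $\theta=X-B$ has infinite variation, a contradiction.

This market therefore has no equilibrium in regular strategies when $c=0$, and exactly one for every $c>0$.
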